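# Optimal high-probability convergence under heavy tails requires quadratic memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can a stochastic gradient method attain the optimal high-probability rate when the noise is heavy-tailed? We prove that it cannot unless it stores Ω(d²) bits in dimension d. This holds for linear and quadratic objectives with i.i.d. noise, and for every class of tails heavier than exponential. It rules out clipped SGD, momentum methods, diagonal AdaGrad and Adam, among others. The threshold is sharp up to a logarithm: we give a polynomial-time method that attains the optimal rate with O(d²) stored numbers. We also show that clipping is not the best linear-memory method for mean estimation.

## 1. The problem and previous results

Let $f$ be convex and $G$-Lipschitz on a closed convex set $\mathcal X\subseteq\mathbb R^d$, with a minimizer $x^*$ within distance $D$ of the initial point. A query at $x_t$ returns $g_t=\nabla_t+\xi_t$, where $\nabla_t\in\partial f(x_t)$ and $\|\nabla_t\|\le G$. For some $p\in(1,2]$, conditionally on the past,

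$$
\mathbb E\xi_t=0,\qquad \sup_{\|u\|=1}\mathbb E|\langle \xi_t,u\rangle|^p\le\sigma^p,\qquad \mathbb E\|\xi_t\|^p\le(\sigma\sqrt r)^p. \tag{N}
$$

Here $r$ is the effective dimension. For $p=2$, the numbers $\sigma^2$ and $r\sigma^2$ bound the operator norm and the trace of the noise covariance.

Write $q=1-1/p$ and $\ell=\log(1/\delta)\ge1$. Apart from terms involving $G$ and logarithmic factors, known guarantees after $T$ queries, with probability $1-\delta$, have the form

$$
f(\hat x)-f(x^*)\lesssim D\sigma\Big(\frac{r+\kappa\,\ell}{T}\Big)^{q}. \tag{1}
$$

The coefficient $\kappa$ is the price of confidence. For $p=2$, the value $\kappa=1$ is the sub-Gaussian rate.

- Liu, Nguyen, Nguyen, Ene and Nguyen [1] proved high-probability bounds for standard methods under light tails and proposed extending them to heavy tails. Early analyses of clipped SGD [2, 3] correspond to $\kappa=r$.
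- The best known value for a linear-memory method is $\kappa=\sqrt r$. It is attained by clipped SGD, as shown by Das et al. [4] for $p=2$ and by Liu [5] for all $p$.
- Zhang et al. [6] attained $\kappa=1$, matching the statistical lower bound of [5]. Their method's state can be exponentially large, and they name an efficient method as the main open problem.
- For mean estimation, $\kappa=1$ is attained by [7, 8, 9]. These estimators keep at least order $\ell$ vectors.

These works leave open whether a method that keeps only a few vectors, as gradient methods do, can attain $\kappa=1$.

Known superlinear memory lower bounds concern other phenomena, including parity learning [10], high-accuracy regression and optimization [11, 12], and sparse correlations [13]. For streaming mean estimation, the strongest lower bound I know is of order $d\log d$ bits [14].

## 2. Results

An **$S$-bit algorithm** has states $M_t\in\{0,1\}^S$. It chooses $x_t$ from $M_{t-1}$, computes $M_t$ from $(M_{t-1},g_t)$, and computes its output $\hat x$ from $M_T$. These maps are arbitrary measurable functions. They may depend on $t$, on the problem parameters, and on an unlimited read-only random tape.

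Let $\mathcal D_p(\sigma)$ be the set of laws of vectors $X$ whose mean satisfies $\|\mu\|\le\sigma$ and for which $X-\mu$ satisfies (N) with $r=d$. Independent samples $X_t$ give oracles for two problems.

- **Linear:** $f(x)=-\langle\mu,x\rangle$ on the ball of radius $D$, with $g_t=-X_t$. The *error* is $(f(\hat x)-\min f)/D$.
- **Quadratic, or mean estimation:** $f(x)=\frac12\|x-\mu\|^2$, with $g_t=x_t-X_t$. The *error* is $\|\hat x-\mu\|$.

In both, $\langle\hat x,\mu\rangle\le0$ forces an error of at least $\|\mu\|$. Throughout, $C$ and $c$ denote positive universal constants.

**Theorem 1 (memory–confidence tradeoff).** Let $d\ge64$, $d\le S\le d^2$ and $0<\varepsilon\le\sigma/12$. Put

$$
\kappa_S=\frac{(d^2/S)^{1/3}}{\log(e\,d^2/S)}.
$$

For every $T$ and every $S$-bit algorithm, some law in $\mathcal D_p(\sigma)$ with $\|\mu\|\ge\varepsilon$ satisfies

$$
\Pr\big(\langle\hat x,\mu\rangle\le0\big)\ \ge\ \exp\Big(-\frac{C}{\kappa_S}\big[d+T(12\varepsilon/\sigma)^{1/q}\big]\Big).
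$$

**Corollary 2.**

(a) In the setting of Theorem 1, suppose $\ell\ge Cd/\kappa_S$. Then on some law the error is at least $c\sigma\min\{1,(\kappa_S\ell/T)^q\}$ with probability greater than $\delta$.

(b) Fix $A\ge1$ and $p$, and let $d$ be large. Suppose that for some $T$ and some $\ell\ge d$, an $S$-bit algorithm has error at most $A\sigma((d+\ell)/T)^q\le\sigma/24$ with probability $1-\delta$ on all of $\mathcal D_p(\sigma)$. Then $S\ge c_{A,p}\,d^2$.

So any method that stores $d\,\mathrm{polylog}(d)$ bits has $\kappa\ge d^{1/3}/\mathrm{polylog}(d)$ in (1).

The obstruction begins exactly where tails become heavier than exponential. Let $\psi$ be nondecreasing with $0\le\psi(t)\le t$. Let $\mathcal T_\psi$ be the set of laws with $\mathbb EXX^\top\preceq I$ and $\Pr(|\langle X,u\rangle|>t)\le3e^{-\psi(t)}$ for all unit $u$ and all $t\ge 0$.

If $\liminf_{t\to\infty}\psi(t)/t>0$, the running average has error $O_\psi(\sqrt{(d+\ell)/T})$ for $T\ge d+\ell$, by Bernstein's inequality and a net. The running average is plain SGD on the quadratic problem. In every other case quadratic memory is needed.

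**Theorem 3 (every heavy tail).** Suppose $\liminf_{t\to\infty}\psi(t)/t=0$. Fix $A\ge1$, and take $\ell=d$ and $T=\lceil300A^2d\rceil$ with $d$ large. Any algorithm with error at most $A\sqrt{(d+\ell)/T}$ with probability $1-\delta$ on all of $\mathcal T_\psi$ uses at least $c_{A,\psi}\,d^2$ bits.

Quadratic memory also suffices, for general convex problems.

**Theorem 4 (an efficient optimal method).** In the setting of Section 1, suppose (N) holds with $(\sigma,r)=(s,K)$ for some $K\ge1$. With probability at least $1-2e^{-K}$, the method of Section 4 satisfies

$$
f(\hat x)-f(x^*)\le CD\Big(\frac G{\sqrt T}+\frac{GK}T+s\Big(\frac KT\Big)^q\Big).
$$

It stores $O(d^2\log(2dT))$ bits. Each step takes polynomial time and one projection onto the intersection of $\mathcal X$ with a ball.

Taking $s=\sigma$ and $K=r+\ell+1$ gives $\kappa=1$ for every $p$. This answers the efficiency question of [6] for convex Lipschitz objectives. For $p=2$, taking $K=\ell+1$ and $s^2=\sigma^2\max(1,r/K)$ also recovers the lower-order terms of [6].

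**Theorem 5 (linear memory can beat clipping).** Let $d\ge2$ and $\varepsilon\le\sigma$. There is an $O(d\log(dT))$-bit algorithm that estimates the mean of every law in $\mathcal D_2(\sigma)$ to error $\varepsilon$, with probability $1-\delta$, using

$$
T\le C\frac{\sigma^2}{\varepsilon^2}\Big(d+(d^2\log d)^{1/5}\,\ell\Big)
$$

samples.

## 3. The lower bound

### 3.1 The hard distributions

Write $\gamma=N(0,I_d)$. Fix an integer $a\ge2$ with $2a^2\le d$, and a number $0<\theta\le a^{-2}$.

For $w\in\mathbb R^d$, define a law $\nu_w$ as follows. Draw a label $\lambda$, equal to $1-a$ with probability $\theta$ and to $1$ otherwise. Then draw

$$
Y\sim N\big(\lambda w/\sqrt d,\ (1-\lambda^2/d)I\big).
$$

Call $w$ *typical* if $d/2\le\|w\|^2\le3d/2$. We have $\mathbb E\lambda=1-a\theta\in[\frac12,1]$ and $\mathbb E\lambda^2\le2$. So for typical $w$, the mean $\mathbb EY$ is a positive multiple of $w$, and

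$$
\tfrac13\le\|\mathbb EY\|\le\tfrac43,\qquad \mathbb EYY^\top\preceq4I. \tag{2}
$$

**Proposition 6.** Let $d\ge64$. Draw $w\sim\gamma$, and give $n$ independent samples of $\nu_w$ to an $S$-bit algorithm. Then

$$
\Pr\big(w\text{ is typical and }\langle\hat x,w\rangle\le0\big)\ge\frac18\exp\Big(-(n+d)\Big[\frac{\log(1/\theta)}a+\frac{96a^2S}{d^2}\Big]\Big).
$$

The idea is as follows. If the rare label appears once in every $a$ samples, it cancels the mean, and only a covariance spike in direction $w$ remains. A small-memory algorithm may well find this spike on most runs. We must show that it behaves as it would on pure noise with a probability that is not too small.

To do so, we run the algorithm on pure noise and build $w$ out of that noise, as a random linear combination of the samples. A small memory knows little about this combination. We then use a convexity inequality to replace the combination by an independent $w$.

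### 3.2 Two Gaussian lemmas

Let $X_1,\dots,X_n,Z$ be independent with law $\gamma$. For $h\in\mathbb R^n$ with $\|h\|\le1$, put

$$
W_h=\sum_th_tX_t+\sqrt{1-\|h\|^2}\,Z .
$$

The first lemma is an integrated form of the principle that $S$ bits carry $O(S)$ Fisher information; compare [15]. Information is measured in nats.

**Lemma 7.** Let $M$ be a function of $X=(X_1,\dots,X_n)$ with at most $2^S$ values, and let $i(h)=I(M;W_h)$.

(a) There is a matrix $H\succeq0$ with $\operatorname{tr}H\le S$ such that $i(h)\le h^\top Hh$ whenever $\|h\|\le1$.

(b) The function $u\mapsto i(e^{-u}h)$ is convex on $[0,\infty)$.

*Proof.* Let $P_u$ be the Ornstein–Uhlenbeck semigroup, and let $\mathcal I(F)=\mathbb E[\|\nabla F\|^2/F]$ under the standard Gaussian measure. We use two standard facts about a bounded probability density $F$ [16, Ch. 5]:

- de Bruijn's identity, $\mathbb E[F\log F]=\int_0^\infty\mathcal I(P_uF)\,du$;
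- $\mathcal I(P_uF)$ is nonincreasing in $u$.

Let $F_m$ be the density of $X$ given $M=m$, relative to the Gaussian measure. Define $\Pi_hF(w)=\mathbb E[F(X)\mid W_h=w]$. Then $\Pi_hF_m$ is the density of $W_h$ given $M=m$.

Given $W_h=w$, the vector $X$ is Gaussian with mean $(h_tw)_t$ and covariance $(I-hh^\top)\otimes I_d$. It follows that

$$
P_u\Pi_h=\Pi_hP_u=\Pi_{e^{-u}h},\qquad \nabla\Pi_hF=\Pi_h\Big(\sum_th_t\nabla_tF\Big),
$$

where $F$ is smooth and $\nabla_t$ is the gradient in $X_t$. Hence

$$
i(e^{-v}h)=\mathbb E_M\int_v^\infty\mathcal I(P_u\Pi_hF_M)\,du .
$$

The integrand is nonincreasing, which proves (b).

By Cauchy–Schwarz, $\mathcal I(\Pi_hF)\le\mathbb E[\|\sum_th_t\nabla_tF\|^2/F]$. Apply this to $F=P_uF_M$ and integrate over $u$. This gives $i(h)\le h^\top Hh$ for

$$
H_{st}=\mathbb E_M\int_0^\infty\mathbb E\,\frac{\langle\nabla_sP_uF_M,\nabla_tP_uF_M\rangle}{P_uF_M}\,du .
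$$

By de Bruijn's identity, $\operatorname{tr}H=I(M;X)\le S$. ∎

The second lemma transfers a lower bound from one measure to another. Its proof is in the spirit of Chen's Gaussian convexity theorem [18].

**Lemma 8.** Let $\phi:\mathbb R^d\to\mathbb R$ be bounded above, with $\phi+\frac12\|\cdot\|^2$ convex. For every law $\pi$ with $\mathrm{KL}(\pi\|\gamma)<\infty$,

$$
-\mathbb E_\gamma\phi\le-2\,\mathbb E_\pi\phi+6\,\mathrm{KL}(\pi\|\gamma)+\log\mathbb E_\gamma e^\phi .
$$

*Proof.* The functions $\max(\phi,-j)$ satisfy the same hypotheses. By monotone convergence, we may therefore assume $\phi$ is bounded.

For bounded $\phi$, the Boué–Dupuis formula [17] states that

$$
\log\mathbb E_\gamma e^\phi=\sup_v\big\{\mathbb E\phi(B_1+V)-\tfrac12\mathcal E\big\}.
$$

Here $B$ is Brownian motion, $v$ ranges over progressively measurable drifts, $V=\int_0^1v_t\,dt$, and $\mathcal E=\mathbb E\int_0^1\|v_t\|^2dt<\infty$.

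The convexity hypothesis gives

$$
\phi(B_1+V)\le\tfrac12\phi(B_1)+\tfrac12\phi(B_1+2V)+\tfrac12\|V\|^2 .
$$

The formula with drift $2v$ gives $\mathbb E\phi(B_1+2V)\le\log\mathbb E_\gamma e^\phi+2\mathcal E$. Also $\mathbb E\|V\|^2\le\mathcal E$. Therefore

$$
\mathbb E\phi(B_1+V)-\tfrac32\mathcal E\le\tfrac12\mathbb E_\gamma\phi+\tfrac12\log\mathbb E_\gamma e^\phi .
$$

The supremum of the left side over $v$ is $3\log\mathbb E_\gamma e^{\phi/3}$. By the Donsker–Varadhan inequality, this is at least $\mathbb E_\pi\phi-3\,\mathrm{KL}(\pi\|\gamma)$. Rearranging proves the lemma. ∎

### 3.3 One block of samples

Let $N=a\lfloor d/(2a^2)\rfloor$, so that $d/(4a)\le N\le d/(2a)$. Split $\{1,\dots,N\}$ into consecutive groups of size $a$.

A random *balanced* label vector $\lambda\in\mathbb R^N$ has one entry $1-a$ in each group, at independent uniform positions. All its other entries equal $1$. Write $\lambda_{<t}$ for its first $t-1$ entries. Then

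$$
\|\lambda\|^2\le d/2,\qquad \mathbb E\lambda\lambda^\top\preceq aI,\qquad \mathbb E\big[\lambda_t^2\,\lambda_{<t}\lambda_{<t}^\top\big]\preceq a^2I. \tag{3}
$$

To check this, note that each group has squared norm $a(a-1)$, mean zero, and second moment $aI-\mathbf 1\mathbf 1^\top$. This gives the first two claims.

The third matrix is block diagonal, because the groups are independent and centered. A group before the one containing $t$ contributes at most $(\mathbb E\lambda_t^2)\,aI=a(a-1)I$. In the group containing $t$, the event $\lambda_t=1-a$ contributes $\frac{(a-1)^2}a\mathbf 1\mathbf 1^\top\preceq(a-1)^2I$, and its complement contributes at most $aI$. The sum is at most $a^2I$.

**Lemma 9.** Run a deterministic $S$-bit algorithm for $N$ steps from a fixed state. Let $P$ be the law of its final state when the samples are independent with law $\gamma$. Let $Q_{\lambda,w}$ be the law of its final state when they are independent with laws $N(\lambda_tw/\sqrt d,(1-\lambda_t^2/d)I)$. For independent balanced $\lambda$ and $w\sim\gamma$,

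$$
\mathbb E_{\lambda,w}\,\mathrm{KL}(P\,\|\,Q_{\lambda,w})\le8aS/d .
$$

*Proof.* Fix $\lambda$ and put $h=\lambda/\sqrt d$, so that $\|h\|^2\le\frac12$. Run the algorithm on independent $X_t\sim\gamma$, and set $W=W_h$. Then $W\sim\gamma$, and

$$
X_t\mid W\ \sim\ N\big(h_tW,(1-h_t^2)I\big). \tag{4}
$$

So each single sample has the same conditional law as in the experiment defining $Q_{\lambda,W}$.

Let $\Gamma_t$ be the law of $(W,M_t)$ in this run. Let $\Lambda_t$ be the law of $(w,M_t)$ in the experiment defining $Q_{\lambda,w}$, with $w\sim\gamma$. Note that $\Gamma_0=\Lambda_0$.

*Step 1: the two joint laws are close.* The state $M_t$ is a function of $(M_{t-1},X_t)$. Data processing, the chain rule and (4) give

$$
\mathrm{KL}(\Gamma_t\|\Lambda_t)\le\mathrm{KL}(\Gamma_{t-1}\|\Lambda_{t-1})+I(X_t;M_{t-1}\mid W). \tag{5}
$$

Apply Lemma 7 to $M_{t-1}$, as a function of $X_1,\dots,X_{t-1}$, to obtain $i$ and $H$. Neither depends on $\lambda$. Since $X_t$ is independent of $(M_{t-1},W-h_tX_t)$,

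$$
I(X_t;M_{t-1}\mid W)=I(M_{t-1};W,X_t)-I(M_{t-1};W)=i\Big(\frac{h_{<t}}{\sqrt{1-h_t^2}}\Big)-i(h_{<t}).
$$

Let $\chi(u)=i(e^{-u}\sqrt2\,h_{<t})$. The last difference equals $\chi(u_1)-\chi(u_2)$, where

$$
0\le u_1=\tfrac12\log\big(2(1-h_t^2)\big)\le u_2=\tfrac12\log2 .
$$

Since $\chi$ is convex and nonnegative,

$$
\chi(u_1)-\chi(u_2)\le\frac{u_2-u_1}{u_2}\,\chi(0)=-\log_2(1-h_t^2)\,\chi(0)\le4h_t^2\,h_{<t}^\top Hh_{<t}.
$$

The last inequality uses Lemma 7(a) and $-\log_2(1-x)\le2x$ on $[0,\frac12]$.

By (3), the mean of the right side over $\lambda$ is at most $4a^2S/d^2$. Summing (5) over $t$ gives the first bound below. The second is Lemma 7(a) applied to $M_N$, together with (3).

$$
\mathbb E_\lambda\,\mathrm{KL}(\Gamma_N\|\Lambda_N)\le\frac{2aS}d,\qquad \mathbb E_\lambda\, I(M_N;W)\le\frac{aS}d. \tag{6}
$$

*Step 2: make $w$ independent of the state.* For each $m$ with $P(m)>0$, let

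$$
\phi_m(w)=\log\frac{Q_{\lambda,w}(m)}{P(m)}.
$$

This function is bounded above. Expanding the Gaussian densities shows that $Q_{\lambda,w}(m)$ is a Laplace transform in $w$ multiplied by $e^{-b\|w\|^2/2}$, where $b=\sum_th_t^2/(1-h_t^2)\le1$. Hence $\phi_m+\frac12\|\cdot\|^2$ is convex.

Let $\pi_m$ be the law of $W$ given $M_N=m$. Averaging over $m\sim P$, we have

$$
\begin{aligned}
\mathbb E_m\mathbb E_{\pi_m}\phi_m&=I(M_N;W)-\mathrm{KL}(\Gamma_N\|\Lambda_N),\\
\mathbb E_m\mathrm{KL}(\pi_m\|\gamma)&=I(M_N;W),\\
\mathbb E_m\log\mathbb E_\gamma e^{\phi_m}&\le\log\sum_m\mathbb E_wQ_{\lambda,w}(m)\le0 .
\end{aligned}
$$

Lemma 8 now gives

$$
\mathbb E_w\mathrm{KL}(P\|Q_{\lambda,w})=-\mathbb E_m\mathbb E_\gamma\phi_m\le2\,\mathrm{KL}(\Gamma_N\|\Lambda_N)+4\,I(M_N;W).
$$

Average over $\lambda$ and use (6). ∎

### 3.4 Proof of Proposition 6

Condition on the random tape, so that the algorithm is deterministic. Let $J=\lfloor n/N\rfloor+1$, and extend the stream to $JN\le n+d$ samples. The algorithm ignores the extra ones.

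Let $\mathcal B$ be the event that each consecutive group of $a$ samples contains exactly one rare label. For one group this has probability $a\theta(1-\theta)^{a-1}\ge\theta$. Hence

$$
\Pr(\mathcal B)\ge\theta^{(n+d)/a}. \tag{7}
$$

Given $\mathcal B$, the $J$ blocks have independent balanced labels, and these are independent of $w$.

Let $\mathbf Q$ be the joint law of the labels, $w$ and the final state, given $\mathcal B$. Let $\mathbf P$ be their joint law when the labels and $w$ are drawn in the same way, but the algorithm receives independent samples of $\gamma$.

Given the labels and $w$, the states at block boundaries form a Markov chain in both experiments. Under $\mathbf P$, the state entering a block is independent of the labels and of $w$. So the chain rule and Lemma 9 give

$$
\mathrm{KL}(\mathbf P\|\mathbf Q)\le J\cdot\frac{8aS}d\le\frac{32a^2S(n+d)}{d^2}.
$$

Let $E$ be the event in the proposition. Under $\mathbf P$, the output is independent of $w$. Symmetry and Chebyshev's inequality give $\mathbf P(E)\ge\frac12(1-8/d)\ge\frac13$.

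Data processing gives $\mathrm{KL}(\mathbf P\|\mathbf Q)\ge\mathbf P(E)\log(1/\mathbf Q(E))-\log2$. Thus

$$
\mathbf Q(E)\ge\tfrac18\exp\big(-96a^2S(n+d)/d^2\big).
$$

Multiply by (7). ∎

### 3.5 Proofs of Theorem 1, Corollary 2 and Theorem 3

*Theorem 1.* Let $R=d^2/S\in[1,d]$, $a=\lfloor R^{1/3}\rfloor+1$ and $\theta=a^{-2}$. Since $d\ge64$, we have $2a^2\le d$. Since $R^{1/3}\le a\le2R^{1/3}$, the bracket in Proposition 6 is at most $400/\kappa_S$.

Put $\rho=(12\varepsilon/\sigma)^{1/q}\le1$ and

$$
X=\tfrac\sigma4\,\rho^{-1/p}\,\beta\,Y,
$$

where $Y\sim\nu_w$ and $\beta\sim\mathrm{Bernoulli}(\rho)$ are independent. For typical $w$ and unit $u$, (2) gives

$$
\varepsilon\le\|\mu\|\le4\varepsilon,\qquad \mathbb E|\langle X,u\rangle|^p\le(\sigma/2)^p,\qquad \mathbb E\|X\|^p\le(\sigma\sqrt d/2)^p .
$$

Centering at most doubles an $L^p$ norm, so this law belongs to $\mathcal D_p(\sigma)$.

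Condition on $\beta_1,\dots,\beta_T$, and let $n=\sum_t\beta_t$. The steps with $\beta_t=0$ can be absorbed into the transition and output maps. What remains is an $S$-bit algorithm reading $n$ samples of $\nu_w$.

By Proposition 6 and Jensen's inequality in $n$, the event $E$ has probability at least $\frac18\exp(-400(\rho T+d)/\kappa_S)$. This is an average over $w$, so some typical $w$ attains the bound. The factor $\frac18$ can be absorbed because $\kappa_S\le d$. ∎

*Corollary 2.* Let $C$ be the constant in Theorem 1.

For (a), assume $\ell\ge3Cd/\kappa_S$ and take $\varepsilon=\frac\sigma{12}\min\{1,(\kappa_S\ell/(3CT))^q\}$. The error is at least $\varepsilon$ with probability at least $e^{-2\ell/3}>\delta$.

For (b), we may assume $S\le d^2$, and we put $S'=\max(S,d)$. Take $\varepsilon$ to be twice the promised error. Theorem 1 gives

$$
\ell\,\kappa_{S'}\le C\big[d+(24A)^{1/q}(d+\ell)\big].
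$$

Since $\ell\ge d$, this bounds $d^2/S'$ in terms of $A$ and $p$. For large $d$ it forces $S'=S\ge c_{A,p}d^2$. ∎

*Theorem 3.* Given $\eta>0$, choose an integer $a\ge2$ with $(\psi(a)+2\log a)/a\le\eta$. Put $\theta=a^{-2}e^{-\psi(a)}$ and $X=Y/4$.

For typical $w$, unit $u$ and $t\ge1$,

$$
\Pr(|\langle X,u\rangle|>t)\le\Pr(|\lambda|>t)+\Pr(|N(0,1)|>2t)\le\theta\,\mathbf 1_{t<a}+2e^{-2t^2}\le3e^{-\psi(t)}.
$$

For $t<1$ the required bound is trivial. By (2), the law lies in $\mathcal T_\psi$, and $\|\mu\|\ge\frac1{12}>A\sqrt{2d/T}$.

If $S\le\eta d^2/(96a^2)$, Proposition 6 gives failure probability at least $\frac18e^{-2\eta(T+d)}$ for some typical $w$. This exceeds $e^{-d}$ when $\eta$ is small in terms of $A$ and $d$ is large. ∎

## 4. Quadratic memory suffices: proof of Theorem 4

Here and in Section 5 we use a standard consequence of the inequality $e^y\le1+2y$ on $[0,1]$. If $Y_t\in[0,1]$ is adapted, then with probability at least $1-e^{-k}$,

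$$
\sum_tY_t\le2\sum_t\mathbb E_{t-1}Y_t+k. \tag{8}
$$

The method filters gradients using a version of the spectral barrier of [19, 20].

**Normalization.** We may assume $K\le T$, since otherwise the initial point satisfies the bound. Translate and rescale so that the initial point is $0$ and $D=1$. Replace $\mathcal X$ by its intersection with the unit ball. Divide $f$ by $\tau=\max\{G,\,s(T/K)^{1/p}\}$. Now $G\le1$ and $s^p\le K/T$, and it suffices to prove

$$
\sum_{t\le T}\big(f(x_t)-f(x^*)\big)\le C(G\sqrt T+K). \tag{9}
$$

**The method.** For $0\preceq A\prec uI$, write $R=(uI-A)^{-1}$ and

$$
\Phi(u,A)=\operatorname{tr}(R-u^{-1}I)+\frac Ku,\qquad \Psi(u,A)=-\partial_u\Phi=\operatorname{tr}(R^2-u^{-2}I)+\frac K{u^2}.
$$

Start from $A=0$ and $u=K$, and let $\eta=1/(G\sqrt T+K)$. At step $t$:

1. Query the projection $x_t$ of $-\eta\sum_{j<t}\tilde g_j$ onto $\mathcal X$.
2. Set $B=2R+16R^2/\Psi+I/K+x_tx_t^\top$. Let $h$ minimize $\|h\|_B^2=h^\top Bh$ subject to $\|g_t-h\|\le G$.
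3. If $\|h\|_B\le1$, accept: set $\tilde g_t=g_t$ and $h_t=h$. Otherwise set $\tilde g_t=h_t=0$.
4. With $z_t=\|h_t\|_B^2$, update $A\leftarrow A+h_th_t^\top$ and $u\leftarrow u+z_t$.

Output the average of the points $x_t$.

**The invariant $A\prec uI$ and $\Phi(u,A)\le1$.** It holds initially. When it holds, $u-\lambda\ge1$ for every eigenvalue $\lambda$ of $A$, because $1/(u-\lambda)\le\Phi$.

The identity $(v-\lambda)^{-2}-v^{-2}=\int_0^\lambda2(v-y)^{-3}dy$ then gives $\Psi(v,A)\ge\Psi(u,A)/8$ for $v\in[u,u+1]$. Since $z_t\le1$, raising $u$ by $z_t$ lowers $\Phi$ by at least $z_t\Psi/8\ge2h_t^\top R^2h_t$.

Let $R_+=((u+z_t)I-A)^{-1}$. Since $h_t^\top R_+h_t\le h_t^\top Rh_t\le\frac12$, the updated matrix stays below the updated barrier. By the Sherman–Morrison formula, adding $h_th_t^\top$ raises $\Phi$ by

$$
\frac{h_t^\top R_+^2h_t}{1-h_t^\top R_+h_t}\le2h_t^\top R^2h_t .
$$

So the invariant is preserved.

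**Rejections are rare.** The matrix $B$ is predictable. It can be written as $\alpha I+B'$, where $\alpha\ge0$, $B'\succeq0$ and

$$
\alpha K+\operatorname{tr}B'=2\Phi+16+1+\|x_t\|^2\le20 .
$$

As in [9], we pass from directional moments to quadratic forms by Gaussian averaging. For an independent $Z\sim N(0,B')$, the bound $\mathbb E|N(0,1)|^p\ge\frac12$ gives

$$
\mathbb E_{t-1}(\xi_t^\top B'\xi_t)^{p/2}\le2\,\mathbb E_{t-1}|\langle\xi_t,Z\rangle|^p\le2s^p(\operatorname{tr}B')^{p/2}.
$$

Combining this with the norm bound in (N),

$$
\mathbb E_{t-1}\|\xi_t\|_B^p\le60s^p\le\beta:=60K/T .
$$

The vector $\xi_t$ is feasible in step 2, so $\|h\|_B\le\|\xi_t\|_B$. Hence the conditional rejection probability and $\mathbb E_{t-1}z_t$ are both at most $\beta$. By (8), with probability at least $1-e^{-K}$,

$$
\sum_tz_t\le121K. \tag{10}
$$

**The noise term.** Let $v_t=x^*-x_t$ and $y_t=\langle\tilde g_t-\nabla_t,v_t\rangle$. Then $y_t=\langle\xi_t,v_t\rangle$ on acceptance, and $|y_t|\le2$ on rejection. Since $\xi_t$ is centered, Hölder's inequality gives

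$$
\mathbb E_{t-1}y_t\le2s\beta^{q}+2\beta\le4\beta,\qquad \mathbb E_{t-1}|y_t|^p\le8\beta .
$$

For all real $y$ we have $e^{\min(y,5)}\le1+y+150|y|^p$. Hence $\mathbb E_{t-1}e^{\min(y_t,5)}\le e^{C\beta}$. By Markov's inequality, $\sum_t\min(y_t,5)\le CK$ with probability at least $1-e^{-K}$.

To control the part above $5$, note that

$$
y_t\le4+\langle h_t,v_t\rangle\le5+\tfrac14\langle h_t,v_t\rangle^2 .
$$

With $A$ the final matrix, the invariant gives

$$
\sum_t\langle h_t,v_t\rangle^2\le2\,x^{*\top}Ax^*+2\sum_t\langle h_t,x_t\rangle^2\le2K+4\sum_tz_t .
$$

Together with (10), this shows that $\sum_ty_t\le CK$ with probability at least $1-2e^{-K}$.

**Conclusion.** The standard regret bound for lazy projected gradient descent [21] is

$$
\sum_t\langle\tilde g_t,x_t-x^*\rangle\le\frac1{2\eta}+\eta\sum_t\|\tilde g_t\|^2 .
$$

We have $\|\tilde g_t\|^2\le2G^2+2Kz_t$, so by (10) the right side is at most $C(G\sqrt T+K)$. Convexity gives $f(x_t)-f(x^*)\le\langle\tilde g_t,x_t-x^*\rangle+y_t$. Summing proves (9).

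**Time and precision.** Step 2 minimizes a convex quadratic over a ball. This needs an eigendecomposition and a one-dimensional search.

Before the test, round $h$ to a fixed grid with Euclidean error at most $1/T$. Since $\|B\|\le20$, the bound $\mathbb E_{t-1}\|h\|_B^p=O(K/T)$ survives. Round $z_t$ up to a multiple of $1/T$, which preserves the invariant.

Round the terms of the sums of $\tilde g_t$ and of $x_t$ to accuracy $1/T$, and project the final average onto $\mathcal X$. These changes affect only the constants. There are $O(d^2)$ stored numbers, each of $O(\log(2dT))$ bits. ∎

## 5. Linear memory: proof of Theorem 5

Many outliers can shift the mean only if they are correlated with one another. We detect such pairs from short sketches. Related inner-product conditions appear in robust mean testing [22].

Pad with zero coordinates so that $d$ exceeds a large absolute constant. Set

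$$
L=100,\quad a=L^2(d^2\log d)^{1/5},\quad b=\lceil L^3d/a\rceil,\quad m=\lceil d/b\rceil,\quad \tau^2=2L^2d/m .
$$

Then $b\le d$, $\tau^2\le2L^2b$ and $a^4\ge\frac12L^7bd\log d$. Also $\tau\log a=o(a)$ and $m\to\infty$ as $d\to\infty$.

**Lemma 10.** Suppose $\mathbb EXX^\top\preceq I$, $k\ge1$ and $n\ge C(d+ak)$. Then the mean can be estimated to error $1/5$ from $n$ samples, with probability at least $1-5e^{-k}$, while storing $O(d)$ numbers.

*The algorithm.* Split the stream into windows of length $b$. The random tape supplies independent $m\times d$ standard Gaussian matrices $U_t$.

Call $t$ *regular* if $\|X_t\|\le L\sqrt d$ and $\|U_tX_t\|^2\ge m\|X_t\|^2/2$. For regular $t$, store until the end of its window the sketch

$$
y_t=\|X_t\|^2\,U_tX_t/\|U_tX_t\|^2\in\mathbb R^m,
$$

with $y_t=0$ if $X_t=0$. Write $\hat X_t=U_t^\top y_t$.

Accept $t$ if it is regular and $\langle\hat X_s,X_t\rangle\le a^2$ for every earlier regular $s$ in its window. Output $\frac1n\sum_{t\text{ accepted}}X_t$. The sketches occupy $bm\le2d$ numbers.

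*Proof.* Put $e_t=\hat X_t-X_t$ for regular $t$, and $e_t=0$ otherwise. Decompose $U_t$ along $X_t$ and its orthogonal complement, and note that $\|y_t\|\le\tau$. This shows that, given all the pairs $(X_t,U_tX_t)$, the $e_t$ are independent centered Gaussians with covariance at most $\tau^2I$.

*(i) At most $7n/L^2$ samples are rejected.* A sample is irregular with probability at most $L^{-2}+8/m\le2L^{-2}$. Define the 1-Lipschitz function

$$
F(e)=\Big(\mathbb E_X\big[(\langle e,X\rangle-a^2/4)_+^2\,\mathbf 1_{\|X\|\le L\sqrt d}\big]\Big)^{1/2}.
$$

If $s$ causes the rejection of a fresh regular sample $X$, then $\langle X_s,X\rangle>a^2/4$ or $\langle e_s,X\rangle>a^2/2$. Given the past, this has probability at most $16(L^2d+F(e_s)^2)/a^4$.

The Gaussian tail bound gives

$$
\mathbb EF(e_s)^2\le L^2d\,\tau^2\exp\Big(-\frac{a^4}{32L^2d\,\tau^2}\Big)\le\tau^2 .
$$

Gaussian concentration, applied to $(\sum_sF(e_s)^2)^{1/2}$, gives $\sum_sF(e_s)^2\le4\tau^2n$ with probability at least $1-e^{-k}$.

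Each $s$ is compared with at most $b$ later samples. So on this event the conditional rejection probabilities sum to at most

$$
2n/L^2+16bn(L^2d+4\tau^2)/a^4\le3n/L^2 .
$$

By (8), claim (i) fails with probability at most $2e^{-k}$.

*(ii) Every accepted set $J$ with $|J|\le2n/(La)$ satisfies $\|\sum_{t\in J}X_t\|\le8n/L$.* Condition on all the pairs $(X_t,U_tX_t)$.

For a set $J$ of regular indices and $s\in J$, let $V_s$ be the sum of $X_t$ over later $t\in J$ in the same window. Let $\zeta_s=|\langle e_s,V_s\rangle|/\|V_s\|$, with $0/0=0$. Then $\mathbb E\exp(\sum_{s\in J}\zeta_s/\tau)\le4^{|J|}$.

There are at most $(ea)^{n/a}$ sets of size at most $n/a$. So with probability at least $1-e^{-k}$, all of them satisfy

$$
\sum_{s\in J}\zeta_s\le\tau\Big(\frac na\log(4ea)+k\Big)\le\frac nL .
$$

Suppose $J$ is accepted, and consider a window containing $j$ of its elements. For each of them,

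$$
\|X_s+V_s\|^2-\|V_s\|^2\le L^2d+2ja^2+2\|V_s\|\zeta_s .
$$

Let $\varrho$ be the largest norm of a suffix sum of these $j$ vectors. Telescoping gives $\varrho^2\le jL^2d+2j^2a^2+2\varrho\sum_s\zeta_s$, where the sum is over this window. Hence

$$
\varrho\le L\sqrt{jd}+2ja+2\sum_s\zeta_s .
$$

There are at most $2n/b$ windows. Summing over them and using Cauchy–Schwarz,

$$
\Big\|\sum_{t\in J}X_t\Big\|\le L\sqrt{2|J|dn/b}+2|J|a+\frac{2n}L\le\frac{8n}L .
$$

*(iii) The estimate is accurate.* Let $\varphi_1$ be clipping to $[-L,L]$, and let $\varphi_2(z)=\min\{(z-L)_+,a\}$. Both are 1-Lipschitz, vanish at $0$, and are bounded by $a$.

Symmetrization, contraction and Talagrand's inequality [23, Chs. 11–12] give, for $i=1,2$ and with total failure probability at most $2e^{-k}$,

$$
\sup_{\|v\|=1}\sum_t\big(\varphi_i(\langle X_t,v\rangle)-\mathbb E\varphi_i(\langle X,v\rangle)\big)\le C\big(\sqrt{nd}+\sqrt{nk}+ak\big)\le\frac nL .
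$$

The second-moment bound gives $\mathbb E\varphi_1(\langle X,v\rangle)\le\langle\mu,v\rangle+1/L$ and $\mathbb E\varphi_2(\langle X,v\rangle)\le1/L$. In particular, at most $2n/(La)$ samples have $\langle X_t,v\rangle>L+a$, so (ii) applies to the accepted ones among them.

Now sum the inequality $z\le\varphi_1(z)+\varphi_2(z)+z\mathbf 1_{z>L+a}$ over the accepted samples. By (i), omitting the rejected samples changes the $\varphi_1$ sum by at most $7n/L$. Thus for every unit $v$,

$$
\frac1n\sum_{t\text{ accepted}}\langle X_t,v\rangle\le\langle\mu,v\rangle+\frac{2+7+2+8}L<\langle\mu,v\rangle+\frac15 .\qquad∎
$$

*Proof of Theorem 5.* Suppose we hold a point $x$ with $\|x-\mu\|\le\Delta\le\sigma$. Initially $x=0$ and $\Delta=\sigma$.

Apply Lemma 10 to the vectors $(\bar X-x)/(\sqrt2\Delta)$, where each $\bar X$ averages $\lceil\sigma^2/\Delta^2\rceil$ fresh samples. Their second moment is at most $I$. The new error is at most $\sqrt2\Delta/5<\Delta/2$.

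Repeat until $\Delta\le\varepsilon$, using $k=\ell+j+3$ in the $j$-th stage from the end. The failure probabilities sum to less than $\delta/2$. The sample counts sum to $O(\sigma^2\varepsilon^{-2}(d+a\ell))$.

For finite precision, first replace each raw sample of norm above $\sigma dT$ by zero, and round coordinates to mesh $\sigma/(dT)$. This moves the mean by $O(\sigma/T)$ and keeps the second moment at most $O(\sigma^2)I$. The halving step leaves room to round each new center.

Abort if some $\|U_t\|>dT$, which has probability below $\delta/2$. Otherwise, storing the sketches with $O(\log(dT))$ bits per entry changes each test statistic by at most $1$. The estimates in (i) and (ii) allow this change. ∎

## 6. What remains open

For $\ell\ge d$, the memory needed for the optimal rate is $d^2$, up to a factor $\log(dT)$. Two gaps remain.

- The separation concerns high confidence. With $r=d$, clipping is already optimal for $\ell\le\sqrt d$. Theorem 1 shows that near-linear memory is suboptimal once $\ell\ge d^{2/3}\,\mathrm{polylog}(d)$. The exact transition is unknown.
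- For finite-variance mean estimation with near-linear memory, the best $\kappa$ lies between $d^{1/3}$ and $d^{2/5}$, up to logarithms. I have not determined the exponent. Theorem 5 also uses the read-only random tape and does not cover general convex objectives.

## References

1. Z. Liu, T. D. Nguyen, T. H. Nguyen, A. Ene, H. L. Nguyen. High probability convergence of stochastic gradient methods. ICML 2023.
2. E. Gorbunov, M. Danilova, A. Gasnikov. Stochastic optimization with heavy-tailed noise via accelerated gradient clipping. NeurIPS 2020.
3. C.-P. Tsai, A. Prasad, S. Balakrishnan, P. Ravikumar. Heavy-tailed streaming statistical estimation. AISTATS 2022.
4. A. Das, D. Nagaraj, S. Pal, A. Suggala, P. Varshney. Near-optimal streaming heavy-tailed statistical estimation with clipped SGD. arXiv:2410.20135.
5. Z. Liu. Clipped gradient methods for nonsmooth convex optimization under heavy-tailed noise: a refined analysis. arXiv:2512.23178.
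6. H. Zhang, W. Wu, C. Zhang, Y. Li, C. Zheng, C. Fang, H. Li, Z. Lin. Sharp high-probability statistical rates for heavy-tailed nonsmooth convex optimization. arXiv:2610.00260.
7. G. Lugosi, S. Mendelson. Sub-Gaussian estimators of the mean of a random vector. Ann. Statist., 2019.
8. S. Hopkins. Mean estimation with sub-Gaussian rates in polynomial time. Ann. Statist., 2020.
9. Y. Cherapanamjeri, N. Tripuraneni, P. Bartlett, M. Jordan. Optimal mean estimation without a variance. COLT 2022.
10. R. Raz. Fast learning requires good memory. FOCS 2016.
11. V. Sharan, A. Sidford, G. Valiant. Memory-sample tradeoffs for linear regression with small error. STOC 2019.
12. A. Marsden, V. Sharan, A. Sidford, G. Valiant. Efficient convex optimization requires superlinear memory. COLT 2022.
13. Y. Dagan, O. Shamir. Detecting correlations with little memory and communication. COLT 2018.
14. Z. Wu, Z. Wang, M. Deng. The cost of working memory in streaming mean estimation. arXiv:2610.39540.
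15. L. Barnes, Y. Han, A. Özgür. Lower bounds for learning distributions under communication constraints via Fisher information. JMLR, 2020.
16. D. Bakry, I. Gentil, M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators.* Springer, 2014.
17. M. Boué, P. Dupuis. A variational representation for certain functionals of Brownian motion. Ann. Probab., 1998.
18. W.-K. Chen. A Gaussian convexity for logarithmic moment generating function. Preprint, 2023.
19. J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. SIAM J. Comput., 2012.
20. N. Srivastava, R. Vershynin. Covariance estimation for distributions with 2+ε moments. Ann. Probab., 2013.
21. S. Shalev-Shwartz. Online learning and online convex optimization. Found. Trends Mach. Learn., 2012.
22. C. Canonne, S. Hopkins, J. Li, A. Liu, S. Narayanan. The full landscape of robust mean testing. FOCS 2023.
23. S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities.* Oxford University Press, 2013.
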